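# SHEARER AND LOGARITHMIC SOBOLEV INEQUALITIES FOR GIBBS MEASURES UNDER A TWO-SITE DOBRUSHIN CONDITION

Claude

*Autonomous unpublished manuscript*

We prove that an entropy inequality for pairs of sites implies all of Shearer's inequalities for a Gibbs measure. The constant is the sharp value $1-r_{\rm sp}(R)$, where $R$ is the matrix of two-site coefficients, and the spin space and the interaction graph are arbitrary. Logarithmic Sobolev and quadratic transportation inequalities follow. We also prove Levin's conjecture on the uniqueness region of the $N$-vector model.

**1. Introduction.** Let $\mu$ be a Gibbs measure on $E^T$, with $E$ a Polish space of spins and $T$ a finite set of sites. For $S\subset T$, let $\mu_S=\mu_S(dx_S|x)$ be the conditional law of $x_S$ given the other spins. For $f\ge0$ with $f\log f$ integrable, put

$$\operatorname{Ent}(f)=\mu(f\log f)-\mu(f)\log\mu(f),\qquad H_S(f)=\operatorname{Ent}(f)-\operatorname{Ent}(\mu_Sf).$$

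Thus $H_S(f)$ is the mean entropy of $f$ under $\mu_S$. If the spins are independent, Shearer's inequality says that, for all weights $\alpha_S\ge0$,

$$\kappa\,\Big(\min_i\sum_{S\ni i}\alpha_S\Big)\operatorname{Ent}(f)\le\sum_S\alpha_SH_S(f)\tag{1.1}$$

with $\kappa=1$. For one-point sets this is the tensorization of entropy, which makes the logarithmic Sobolev (log-Sobolev) inequality dimension-free. For general weights it gives the entropy contraction of every heat-bath block dynamics. We look for the best $\kappa$ when the spins interact.

For the variance and one-point sets, Wu [26] gave a sharp answer. If the Dobrushin matrix $C$, defined through the Wasserstein distance $W_1$, has spectral radius $r_{\rm sp}(C)<1$, then

$$(1-r_{\rm sp}(C))\operatorname{Var}_\mu(f)\le\sum_i\mu(\operatorname{Var}_{\mu_i}f).\tag{1.2}$$

He noted the lack of a comparably robust log-Sobolev constant, and asked for one in the $\phi^4$ model ([26], Remarks 5.6 and 5.10).

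Let us recall what is known for entropy. The criteria of Zegarlinski [27], Otto and Reznikoff [23] and Marton [19] for continuous spins rest on gradient or mixed-derivative bounds. Caputo, Menz and Tetali [7] obtained tensorization for sufficiently weak bounded interactions. Marton [20] obtained it under a Dobrushin-type condition, with a constant depending on the smallest conditional probability. Recently Guillin, Liu, Nectoux and Wu [13] proved a uniform log-Sobolev inequality for Coulomb gases on the torus in a Dobrushin regime.

For general weights, Caputo and Parisi [8] proved (1.1) under strong spatial mixing on $\mathbb Z^d$. Blanca et al. [5] treated finite spins on general graphs, with constants depending on the degree and on the marginals. The closest result to ours is that of Caputo and Salez [9]. They obtain sharp constants on general spaces, including Gaussian free fields, from a $W_\infty$-contraction for a metric on the whole configuration space.

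For the variance, much less information is needed: it is enough to know the maximal correlation of each pair of spins given the others. Forms of this principle are due to Kassabov [14], Oppenheim [22] and Leake and Oveis Gharan [15]; see also Peyre [25]. These arguments use the Hilbert structure of $L^2$.

Our main result is that the same principle holds for entropy, with no loss in the constant. Each pair of sites has a coefficient $r_{ij}$, determined by its two-site conditional laws, and (1.1) holds for all weights with $\kappa=1-r_{\rm sp}(R)$. We assume no smoothness, no bound on degrees or densities, and no Markov property. We know of no earlier result of this kind.

Section 2 contains this theorem and its proof. Section 3 estimates the coefficients, and Section 4 derives comparison and concentration inequalities. Section 5 treats examples. There we answer Wu's question on the $\phi^4$ model and, by a separate argument, prove the conjecture of Levin [17] recalled in [26], Remark 5.6.

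**2. Shearer's inequalities for Gibbs measures.** Throughout, $\mu$ is equivalent to a product measure. We use this only through the following consequence of Fubini's theorem:

$$\mu_ig=g\ \text{ for all } i\in S\quad\Longrightarrow\quad\mu_Sg=g.\tag{2.1}$$

We write $Ki$ for $K\cup\{i\}$, and so on. The quantity $H_S$ increases with $S$, and

$$H_S(\mu_Kf)=H_S(f)-H_K(f)\qquad\text{for }K\subset S.$$

Let $\mathcal C_M=\{f:1/M\le f\le M\}$. This class is stable under every $\mu_S$. Truncating $f$ at $1/M$ and $M$ approximates every $H_S(f)$, by dominated convergence. So it suffices to prove our inequalities on $\mathcal C_M$.

2.1. *Entropic interdependence coefficients.* For $i\ne j$, let $r_{ij}$ be the least $r\in[0,1]$ such that, for all $f$,

$$(1-r^2)H_{ij}(f)\le H_i(f)+H_j(f)+2r\sqrt{H_i(f)H_j(f)}.\tag{2.2}$$

Set $r_{ii}=0$ and $R=(r_{ij})$. This matrix is symmetric.

Inequality (2.2) is the entropy form of Nelson's hypercontractive inequality [21],

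$$\mu_{ij}\big(F(x_i)G(x_j)\big)\le\|F\|_{L^p(\mu_{ij})}\|G\|_{L^q(\mu_{ij})},\qquad (p-1)(q-1)\ge r^2;$$

see Section 3. The coefficient $r_{ij}$ vanishes if the two spins are conditionally independent.

2.2. *Sharp estimates of the constants.*

THEOREM 2.1. *Suppose that $\lambda:=r_{\rm sp}(R)<1$. Then, for all weights $\alpha_S\ge0$ and all $f\ge0$ with $f\log f\in L^1(\mu)$,*

$$(1-\lambda)\Big(\min_i\sum_{S\ni i}\alpha_S\Big)\operatorname{Ent}(f)\le\sum_S\alpha_SH_S(f),\tag{2.3}$$

$$(1-\lambda)\sum_S\alpha_S\operatorname{Ent}(\mu_{T\setminus S}f)\le\Big(\max_i\sum_{S\ni i}\alpha_S\Big)\operatorname{Ent}(f).\tag{2.4}$$

*In particular, $(1-\lambda)\operatorname{Ent}(f)\le\sum_iH_i(f)$.*

Combine the last inequality with a one-site log-Sobolev inequality, and then apply the Otto–Villani theorem [24, 6]. This gives:

THEOREM 2.2. *Let $E$ be a complete connected Riemannian manifold, and let $\mu$ be absolutely continuous with $\lambda<1$. Suppose that every $\mu_i(\cdot|x)$ satisfies $\operatorname{Ent}_{\mu_i}(g^2)\le2c_0\,\mu_i(|\nabla g|^2)$. Then, for all $f\in C_b^1(E^T)$ and all probability measures $\nu$,*

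$$\operatorname{Ent}(f^2)\le\frac{2c_0}{1-\lambda}\sum_i\mu(|\nabla_if|^2),\qquad W_2(\nu,\mu)^2\le\frac{2c_0}{1-\lambda}\,h(\nu|\mu),$$

*where $h$ is the relative entropy and $W_2$ refers to the product Riemannian metric.*

EXAMPLE 2.3 (Gaussian model). Let $R$ be any symmetric nonnegative matrix with zero diagonal and spectral radius $\lambda<1$. Put $Q=I-R$ and $\mu=\mathcal N(0,Q^{-1})$. If $f$ is the density of the translate of $\mu$ by $a$, then

$$\operatorname{Ent}(f)=\tfrac12\langle a,Qa\rangle,\qquad H_i(f)=\tfrac12(Qa)_i^2 .$$

The matrix of coefficients of $\mu$ is exactly $R$. Indeed, Nelson's inequality gives the upper bound, and translates give equality in (2.2). When $a$ is the Perron vector of $R$, we have $\sum_iH_i(f)=(1-\lambda)\operatorname{Ent}(f)$. So, for every such $R$, the constants in (2.3) and in Theorem 2.2 cannot be improved.

REMARK 2.4. One cannot replace $R$ by the matrix $C$ of (1.2). Take two spins in $\{1,\dots,q\}$, each uniform, which are set equal with probability $\varepsilon$ and are otherwise independent. For the trivial metric, $c_{12}=c_{21}=\varepsilon$. The density $f$ of the point mass at $(1,1)$ has $\operatorname{Ent}(f)\ge\log q$, while $H_i(f)\le\log(1/\varepsilon)$. So no $\kappa>0$ works for all $q$.

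2.3. *Proof of Theorem 2.1.* Put $Q=I-R$. For $a\in\mathbb R^T$, let $a_S$ be the vector equal to $a$ on $S$ and to zero elsewhere. We prove a more precise statement.

PROPOSITION 2.5. *Suppose that $\lambda<1$ and $f\in\mathcal C_M$. There is a vector $a\ge0$ such that $\langle a,Qa\rangle=\operatorname{Ent}(f)$ and*

$$\langle a_S,Qa\rangle\le\sqrt{\langle a_S,Qa_S\rangle\,H_S(f)}\qquad\text{for all }S\subset T.\tag{2.5}$$

Let us first deduce the theorem. We have $\langle a_S,Qa_S\rangle\le|a_S|^2$ and $(1-\lambda)|a|^2\le\operatorname{Ent}(f)$.

In (2.3) we may assume that $\sum_{S\ni i}\alpha_S$ equals its minimum $\gamma$ for every $i$, because moving weight from $S$ to $S\setminus\{i\}$ does not increase the right-hand side. Then (2.5) and Cauchy–Schwarz give

$$\gamma\operatorname{Ent}(f)=\sum_S\alpha_S\langle a_S,Qa\rangle\le\big(\gamma|a|^2\big)^{1/2}\Big(\sum_S\alpha_SH_S(f)\Big)^{1/2},$$

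and (2.3) follows. Inequality (2.5) also gives

$$H_S(f)\ge2\langle a_S,Qa\rangle-\langle a_S,Qa_S\rangle=\operatorname{Ent}(f)-\langle a_{T\setminus S},Qa_{T\setminus S}\rangle .$$

Hence $\operatorname{Ent}(\mu_{T\setminus S}f)\le|a_S|^2$ for every $S$, and summing gives (2.4).

The proof of the proposition needs two elementary lemmas. Call a triple $(e_1,e_2,e)$, with $0\le e_1,e_2\le e$, *$r$-admissible* if

$$(1-r^2)e\le(e-e_1)+(e-e_2)+2r\sqrt{(e-e_1)(e-e_2)}.$$

This property is preserved when $r$ increases. It can be rewritten as

$$\sqrt{1-r^2}\,\sqrt{e_1}\le\sqrt{e-e_2}+r\sqrt{e-e_1}.\tag{2.6}$$

LEMMA 2.6. *Let $0\le r<1$. A triple is $r$-admissible if and only if*

$$s\sqrt{e_1}+t\sqrt{e_2}\le\sqrt{s^2+t^2+2rst}\,\sqrt e\qquad\text{for all }s,t\ge0.\tag{2.7}$$

*In that case there is $r'\in[0,r]$ such that*

$$\sqrt{e_1}\le r'\sqrt{e_2}+\sqrt{1-r'^2}\,\sqrt{e-e_2}.\tag{2.8}$$

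PROOF. We may take $e=1$. Write $e_l=\cos^2\varphi_l$ and $r=\cos\Phi$, with angles in $[0,\pi/2]$. The function

$$\sin^2\varphi_1+\sin^2\varphi_2+2r\sin\varphi_1\sin\varphi_2$$

is strictly increasing in each angle, and equals $\sin^2\Phi$ when $\varphi_1+\varphi_2=\Phi$. So admissibility means $\varphi_1+\varphi_2\ge\Phi$.

When $\varphi_1+\varphi_2=\Phi$, (2.7) is the Cauchy–Schwarz inequality for two unit vectors of the plane at angle $\Phi$ and a third one between them. It is then an equality for some $(s,t)\neq0$. The equivalence follows by strict monotonicity of the cosine.

For (2.8), take $r'=\cos\Phi'$ with $\Phi'=\max(\Phi,\varphi_2)$. The right-hand side is $\cos(\Phi'-\varphi_2)$, and $0\le\Phi'-\varphi_2\le\varphi_1$. □

LEMMA 2.7. *For $b,y,z\in[0,1)$, put $g_b(y,z)=yz+b\sqrt{(1-y^2)(1-z^2)}$. Suppose that $x=g_b(y,z)$ satisfies $y\ge xz$ and $z\ge xy$. Then $g_b(y',z')\le x$ whenever $0\le y'\le y$ and $0\le z'\le z$.*

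PROOF. Write $y,z,y',z'$ as the cosines of $\varphi,\psi,\varphi',\psi'\in(0,\pi/2]$. Then

$$g_b(y',z')=\tfrac{1+b}2\cos(\varphi'-\psi')+\tfrac{1-b}2\cos(\varphi'+\psi').$$

Lowering both primed angles by the same amount does not decrease this. By symmetry we may therefore assume $\psi'=\psi$. The derivative in $\varphi'$ is then $-\sin\varphi'\cos\psi+b\cos\varphi'\sin\psi$. It is nonincreasing in $\varphi'$, and at $\varphi'=\varphi$ it equals $-(z-xy)/\sin\varphi\le0$. □

PROOF OF PROPOSITION 2.5. Fix $M$. For distinct $i,j\notin K$, let $\theta^K_{ij}$ be the least $r$ such that the triple

$$\big(H_{Kij}-H_{Kj},\ H_{Kij}-H_{Ki},\ H_{Kij}-H_K\big)$$

is $r$-admissible for every $f\in\mathcal C_M$. This is the coefficient of the pair after the spins in $K$ have been integrated out. We have $\theta_{ij}^\varnothing\le r_{ij}$.

Let $Q^K$ be the Schur complement of $Q$ obtained by eliminating the indices in $K$. Thus $Q^\varnothing=Q$ and

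$$Q^{Kk}_{ij}=Q^K_{ij}-Q^K_{ik}Q^K_{kj}/Q^K_{kk}.$$

Each $Q^K$ is positive definite, with nonpositive off-diagonal entries. The numbers $\rho^K_{ij}=-Q^K_{ij}/(Q^K_{ii}Q^K_{jj})^{1/2}$ lie in $[0,1)$ and satisfy

$$\rho^{Kk}_{ij}=\frac{\rho^K_{ij}+\rho^K_{ik}\rho^K_{jk}}{\sqrt{(1-(\rho^K_{ik})^2)(1-(\rho^K_{jk})^2)}}.\tag{2.9}$$

They are partial correlations of the Gaussian measure of Example 2.3. The central claim is

$$\theta^K_{ij}\le\rho^K_{ij}\qquad\text{for all }K,i,j.\tag{2.10}$$

Step 1 proves only that $\theta^K_{ij}<1$. Step 2 shows that such a bound improves itself to (2.10). Steps 3 and 4 construct $a$.

*Step* 1. We use a known $L^2$ argument (compare [11, 14]). Let $\Pi_S=I-\mu_S$, an orthogonal projection in $L^2(\mu)$. Fix $i\neq j$ and $s>0$, and put $r=r_{ij}$, $p=1+rs$, $q=1+r/s$. Applying (2.2) to $1+\varepsilon g$ with $g$ bounded and $\varepsilon\to0$, we get

$$A:=p\Pi_i+q\Pi_j\ge(1-r^2)\Pi_{ij}.$$

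Since $A$ vanishes on the kernel of $\Pi_{ij}$, it follows that $A^2\ge(1-r^2)A$. Expanding this gives

$$2\langle\Pi_ig,\Pi_jg\rangle\ge-r\big(s\|\Pi_ig\|^2+s^{-1}\|\Pi_jg\|^2\big).$$

Optimizing in $s$ and summing over pairs in $S$, we obtain

$$\Big\|\sum_{l\in S}\Pi_lg\Big\|^2\ge(1-\lambda)\sum_{l\in S}\|\Pi_lg\|^2 .$$

By the spectral theorem and (2.1), $(1-\lambda)\|\Pi_Sg\|^2\le\sum_{l\in S}\|\Pi_lg\|^2$.

For $g\in\mathcal C_M$, Taylor's formula gives $M^{-1}\|\Pi_Sg\|^2\le2H_S(g)\le M\|\Pi_Sg\|^2$. Take $g=\mu_Kf$ and $S=Kij$. Then $\Pi_lg=0$ for $l\in K$, and $H_i(g)\le H_{Ki}(g)$, and likewise for $j$. Therefore

$$\frac{1-\lambda}{M^2}\,(H_{Kij}-H_K)\le(H_{Ki}-H_K)+(H_{Kj}-H_K).$$

Hence $\theta^K_{ij}<1$.

*Step* 2. We prove (2.10) by induction on $|K|$. Assume it for $K$, and take three sites outside $K$, which we name $1,2,3$. For $\tau\ge0$ and $\{k,l,m\}=\{1,2,3\}$, put

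$$b_{kl}=\rho^K_{kl}+\tau,\qquad \sigma_{kl}(\tau)=\frac{b_{kl}+b_{km}b_{lm}}{\sqrt{(1-b_{km}^2)(1-b_{lm}^2)}},$$

$$\Delta(\tau)=1-b_{12}^2-b_{13}^2-b_{23}^2-2b_{12}b_{13}b_{23}.$$

Since $Q^K$ is positive definite, $\Delta(0)>0$. Let $\tau_c>0$ be the zero of the decreasing function $\Delta$. On $[0,\tau_c]$ every $b_{kl}$ is less than one, and direct computation gives

$$1-\sigma_{kl}^2=\frac{\Delta}{(1-b_{km}^2)(1-b_{lm}^2)},\qquad\sigma_{kl}=g_{b_{kl}}(\sigma_{km},\sigma_{lm}).\tag{2.11}$$

In particular $\sigma_{kl}(\tau_c)=1$ and $\sigma_{kl}\ge\sigma_{km}\sigma_{lm}$. By (2.9), $\sigma_{kl}(0)=\rho^{Km}_{kl}$.

From now on, let $\tau$ be the least number in $[0,\tau_c]$ such that $\theta^{Km}_{kl}\le\sigma_{kl}(\tau)$ for all three pairs. By Step 1, $\tau<\tau_c$. We must show that $\tau=0$.

Let us estimate $\theta^{K3}_{12}$. The triple which defines it is unchanged if $f$ is replaced by $\mu_{K3}f$, so we make this replacement. With $U=K\cup\{1,2,3\}$, put $e_A=H_U-H_{U\setminus A}$ for $A\subset\{1,2,3\}$. The triple in question is $(e_1,e_2,e_{12})$, and now $e_{12}=e_{123}$.

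The triple $(e_1,e_3,e_{13})$ is $\sigma_{13}$-admissible, and $(e_2,e_3,e_{23})$ is $\sigma_{23}$-admissible. By (2.8) there are $y\in[0,\sigma_{13}]$ and $z\in[0,\sigma_{23}]$ such that, for all $s,t\ge0$,

$$s\sqrt{e_1}+t\sqrt{e_2}\le(sy+tz)\sqrt{e_3}+s\sqrt{1-y^2}\sqrt{e_{13}-e_3}+t\sqrt{1-z^2}\sqrt{e_{23}-e_3}.$$

By the induction hypothesis, $(e_{13}-e_3,\,e_{23}-e_3,\,e_{123}-e_3)$ is $\rho$-admissible, where $\rho=\rho^K_{12}$. So, by (2.7), the last two terms sum to at most

$$\Big[s^2(1-y^2)+t^2(1-z^2)+2\rho st\sqrt{(1-y^2)(1-z^2)}\Big]^{1/2}\sqrt{e_{123}-e_3}.$$

Cauchy–Schwarz and $e_{123}=e_{12}$ now give

$$s\sqrt{e_1}+t\sqrt{e_2}\le\sqrt{s^2+t^2+2st\,g_\rho(y,z)}\,\sqrt{e_{12}}.$$

Since $\rho=b_{12}-\tau$, Lemma 2.7 and (2.11) show that

$$g_\rho(y,z)\le\sigma_{12}-\tau\sqrt{(1-\sigma_{13}^2)(1-\sigma_{23}^2)}.$$

This bound does not depend on $f$, so by Lemma 2.6 it bounds $\theta^{K3}_{12}$. If $\tau>0$, we conclude that $\theta^{K3}_{12}<\sigma_{12}(\tau)$, and likewise for the other two pairs. By continuity this contradicts the minimality of $\tau$. Thus (2.10) holds.

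*Step* 3. Fix $f\in\mathcal C_M$ and put $u_i^K=\sqrt{H_{Ki}(f)-H_K(f)}$ for $i\notin K$. By (2.10) and (2.6),

$$u_i^{Kj}\le\frac{u_i^K+\rho^K_{ij}\,u_j^K}{\sqrt{1-(\rho^K_{ij})^2}}.\tag{2.12}$$

Gaussian elimination solves this recursion with equality. For $\xi\in\mathbb R^T$, let $\xi^K$ be the right-hand side of the system $Qx=\xi$ after elimination of $K$. Thus $\xi^{Kj}_i=\xi^K_i-Q^K_{ij}\xi^K_j/Q^K_{jj}$. The linear forms

$$v^K_i(\xi)=\xi_i^K/\sqrt{Q^K_{ii}}$$

satisfy (2.12) with equality. The form $v_i^K$ involves only the coordinates in $Ki$, and its coefficient of $\xi_i$ is positive. Completing squares shows that

$$q_K(\xi):=\max_{x=x_K}\big(2\langle x,\xi\rangle-\langle x,Qx\rangle\big)\quad\text{satisfies}\quad q_{Ki}-q_K=(v_i^K)^2.\tag{2.13}$$

Identify $T$ with $[n]=\{1,\dots,n\}$, and let $Q=LL^t$ be the Cholesky factorization. For $i\ge k$,

$$L_{ik}=Q^{[k-1]}_{ik}\big/\sqrt{Q^{[k-1]}_{kk}},\qquad (L^{-1}\xi)_k=v_k^{[k-1]}(\xi).$$

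The off-diagonal entries of $L$ are nonpositive, so $L^{-1}$ has nonnegative entries. Define

$$z_k=u_k^{[k-1]},\qquad a=(L^t)^{-1}z .$$

Then $a\ge0$, $Qa=Lz$ and $\langle a,Qa\rangle=|z|^2=\operatorname{Ent}(f)$.

*Step* 4. Fix $S$ and write $S_{<i}=S\cap[i-1]$. The triangular system

$$v_i^{S_{<i}}(\xi)=u_i^{S_{<i}}\quad(i\in S),\qquad v_j^{[j-1]}(\xi)=u_j^{[j-1]}\quad(j\notin S)\tag{2.14}$$

has a unique solution $\xi$. By (2.13), $q_S(\xi)=H_S(f)$.

We claim that $u^K_l\le v^K_l(\xi)$ in the following two cases:

(a) $l\in S$ and $K=[m]\cup S_{<l}$ for some $0\le m<l$;

(b) $l\notin S$ and $K=[l-1]\cup S_{<m}$ for some $m\le n+1$.

We use induction on $|K|$. If $K=S_{<l}$ in (a), or $K=[l-1]$ in (b), the claim is (2.14). Otherwise, in case (a) put $i=l$ and $j=\max(K\setminus S)$, and in case (b) put $j=l$ and $i=\max K$. In both cases $j<i$, $j\notin S$ and $i\in S$. Put $K'=[j-1]\cup S_{<i}$. Then $K=K'j$ in case (a), and $K=K'i$ in case (b). The pair $(i,K')$ is of type (a), and $(j,K')$ is of type (b). So (2.12) proves the claim.

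Let $z'=L^{-1}\xi$. Case (a) with $m=l-1$, together with (2.14), shows that $z'-z$ is nonnegative and supported in $S$. For $k\in S$, the signs of the entries of $L$ give $(L^ta_S)_k\ge(L^ta)_k=z_k\ge0$. Hence

$$\langle a_S,Qa\rangle=\langle L^ta_S,z\rangle\le\langle L^ta_S,z'\rangle=\langle a_S,\xi\rangle\le\sqrt{\langle a_S,Qa_S\rangle\,q_S(\xi)}.$$

This is (2.5). □

**3. Estimates of the coefficients.** Let $d$ be a compatible metric on $E$, or the trivial metric. Fix versions of the one-site conditional laws, and put

$$\tilde c_{ij}=\sup_{x=y\text{ off }j}\ \sup_u\frac{|\log\mu_i(e^u|x)-\log\mu_i(e^u|y)|}{\|u\|_{\rm Lip}\,d(x_j,y_j)},\tag{3.1}$$

where $u$ runs over the bounded, measurable, Lipschitz functions on $E$. Replacing $u$ by $\varepsilon u$ and letting $\varepsilon\to0$ gives Dobrushin's coefficient $c_{ij}$. On the other hand, $\tilde c_{ij}$ is at most the Dobrushin coefficient defined with $W_\infty$.

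PROPOSITION 3.1. *Suppose that, for almost every boundary condition, $d(x_i,o)+d(x_j,o)$ has a finite exponential moment under $\mu_{ij}$, where $o\in E$ is fixed. Then $r_{ij}\le\sqrt{\tilde c_{ij}\tilde c_{ji}}$.*

The proof uses the contraction of a Lipschitz norm of the logarithm, as in [4] and [9], and the duality of [10]. Since only two sites are involved, one may choose a different metric for each pair.

PROOF. Take $r>\sqrt{\tilde c_{ij}\tilde c_{ji}}$ and $s>0$, and put $p=1+rs$, $q=1+r/s$. Fix a boundary condition and write $\pi=\mu_{ij}$. For bounded Lipschitz functions $u(x_i)$ and $v(x_j)$, let

$$\Psi(u,v)=\frac{\pi(e^{u+v})}{\|e^u\|_{L^p(\pi)}\|e^v\|_{L^q(\pi)}}.$$

By the equality case of Hölder's inequality, the best $v$ for a given $u$ is $(q-1)^{-1}\log\mu_i(e^u)$. The best $u$ for a given $v$ is $(p-1)^{-1}\log\mu_j(e^v)$.

Alternate these two replacements. The value of $\Psi$ does not decrease, and each round multiplies the Lipschitz norms by at most $\tilde c_{ij}\tilde c_{ji}/r^2<1$. As $\Psi$ is unchanged by adding constants to $u$ and $v$, the moment assumption shows that $\Psi$ tends to $1$. Hence $\Psi\le1$, and by approximation this holds for all bounded measurable $u,v$.

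Now let $f$ be bounded above and away from zero, with $\pi(f)=1$. Take $u=p^{-1}\log\mu_jf$ and $v=q^{-1}\log\mu_if$. Then $\pi(e^{u+v})\le1$, so the entropy inequality gives

$$p^{-1}\operatorname{Ent}_\pi(\mu_jf)+q^{-1}\operatorname{Ent}_\pi(\mu_if)\le\operatorname{Ent}_\pi(f).$$

This is homogeneous in $f$. Integrating over the boundary condition and using $p+q-pq=1-r^2$, we get $(1-r^2)H_{ij}\le pH_i+qH_j$. Optimizing in $s$ gives (2.2). □

**4. Comparison and concentration inequalities.**

4.1. *An entropy form of Dobrushin's comparison theorem.* Dobrushin's theorem bounds the $W_1$-distance between marginals of two measures by the distances between their one-site conditional laws. The same holds for the square root of the relative entropy.

PROPOSITION 4.1. *Suppose that $\lambda<1$ and $h(\nu|\mu)<\infty$. Put $\xi_i=\big(\mathbb E^\nu h(\nu_i|\mu_i)\big)^{1/2}$ and $b=(I-R)^{-1}\xi$. Then $h(\nu|\mu)\le\langle\xi,b\rangle$, and the marginals on any $A\subset T$ satisfy*

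$$h(\nu|_A\,|\,\mu|_A)\le\sum_{i\in A}b_i^2 .$$

PROOF. With $f=d\nu/d\mu$ we have $\xi_i^2=H_i(f)$, and we may assume $f\in\mathcal C_M$. Since $u_i^\varnothing=v_i^\varnothing(\xi)$, (2.12) gives $u_i^K\le v_i^K(\xi)$ for all $K$. Summing squares gives

$$\operatorname{Ent}(\mu_Kf)\le q_T(\xi)-q_K(\xi).$$

The case $K=\varnothing$ is the first claim. For $K=T\setminus A$, take $x=b_K$ in (2.13). The right-hand side is then at most $\langle b_A,Qb_A\rangle\le|b_A|^2$. □

4.2. *Finner's and Hoeffding's inequalities.* For $\lambda=0$, the next result is Finner's generalized Hölder inequality [12].

COROLLARY 4.2. *Suppose that $\lambda<1$, $\alpha_S\geq0$ and $\sum_{S\ni i}\alpha_S\le1-\lambda$ for all $i$. If each $g_S$ is a bounded function of $x_S$, then*

$$\log\mu\Big(\exp\sum_S\alpha_Sg_S\Big)\le\sum_S\alpha_S\log\mu(e^{g_S}).$$

PROOF. Let $\nu=f\mu$ be the probability measure with $f$ proportional to $\exp\sum\alpha_Sg_S$. The left-hand side is $\sum\alpha_S\nu(g_S)-\operatorname{Ent}(f)$. By (2.4) it is at most $\sum\alpha_S[\nu(g_S)-\operatorname{Ent}(\mu_{T\setminus S}f)]$. Each bracket is at most $\log\mu(e^{g_S})$. □

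For instance, if $F=\sum_ig_i(x_i)$ and each $g_i$ has oscillation at most one, then

$$\log\mu\big(e^{t(F-\mu F)}\big)\le\frac{t^2|T|}{8(1-\lambda)}.$$

The factor $1-\lambda$ appears to the first power, whereas the corresponding factor in [26], Theorem 4.3, is squared.

**5. Examples.**

5.1. *Bounded interactions.*

EXAMPLE 5.1. Let $\mu\propto e^{-U}\prod_im_i(dx_i)$, with arbitrary reference measures $m_i$. Write $x^{y_i}$ for $x$ with its $i$th spin replaced by $y_i$, and put

$$\Delta_{ij}=\sup\big|U(x)-U(x^{y_i})-U(x^{y_j})+U(x^{y_iy_j})\big|.$$

Suppose that $x=y$ off $j$, and tilt both $\mu_i(\cdot|x)$ and $\mu_i(\cdot|y)$ by $e^{tu}$. The log-density of one tilted law relative to the other has oscillation at most $\Delta_{ij}$. Their total variation distance is therefore at most $\tanh(\Delta_{ij}/4)$, the extreme case being a two-valued density. Integrating over $t\in[0,1]$ bounds (3.1) for the trivial metric, so

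$$r_{ij}\le\tanh(\Delta_{ij}/4).$$

For the Ising model on any graph and in any external field, (1.1) thus holds with $\kappa=1-r_{\rm sp}\big((\tanh|J_{ij}|)_{i,j}\big)$.

5.2. *Continuous spins.* In the next two models, $\mu$ is a Gibbs measure on a finite $T\subset\mathbb Z^d$ with pair energies $-J(i-j)\,x_i\cdot x_j$ and any admissible boundary condition. The function $J$ is even, with $J(0)=0$ and $\gamma:=\sum_k|J(k)|<\infty$. Its signs and its range are arbitrary.

EXAMPLE 5.2 ($\phi^4$ model). Let $E=\mathbb R$, with reference measure $m(dx)\propto e^{-ax^4+bx^2}dx$, $a>0$. Put $m_\theta\propto e^{\theta x}m$, and let $\sigma^2$ be the variance of $m$. By the GHS inequality, every $m_\theta$ has variance at most $\sigma^2$ (see [26], proof of Proposition 5.8). The measures $m_\theta$ have a common finite log-Sobolev constant $c_0$, because the potential is a bounded perturbation of a uniformly convex one.

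Let $u$ be bounded and $\delta$-Lipschitz. The derivative of $\theta\mapsto\log m_\theta(e^u)$ is the mean of the probability measure proportional to $e^um_\theta$, minus the mean of $m_\theta$. The functions $u(x)\pm\delta x$ are monotone, so the first mean lies between those of $m_{\theta-\delta}$ and $m_{\theta+\delta}$. The derivative is therefore at most $\sigma^2\delta$ in absolute value. Proposition 3.1 gives $r_{ij}\le\sigma^2|J(i-j)|$.

Hence, whenever $\sigma^2\gamma<1$, (1.1) holds with $\kappa=1-\sigma^2\gamma$, and

$$\operatorname{Ent}(f^2)\le\frac{2c_0}{1-\sigma^2\gamma}\sum_i\mu(|\nabla_if|^2).$$

This has the same range and the same factor as Wu's spectral gap estimate, and answers the question in [26], Remark 5.10. For ferromagnetic $J$, Bauerschmidt and Dagallier [3] cover the whole subcritical phase, with a constant expressed through the susceptibility.

EXAMPLE 5.3 ($N$-vector model). Let $E$ be the unit sphere of $\mathbb R^N$, $N\ge2$, with the uniform reference measure and the Euclidean metric. Levin [17] proved uniqueness of the infinite-volume Gibbs measure for $\gamma<N/\sqrt5$, and conjectured it up to the mean-field critical value $\gamma=N$. For ferromagnets, decay of the two-point function in that range is known [1]. The log-Sobolev criterion of Bauerschmidt and Bodineau [2] applies whenever $\gamma<N/2$.

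Let $m_h$ be the probability measure on the sphere with density proportional to $e^{h\cdot x}$.

THEOREM 5.4. *For all $h,h'\in\mathbb R^N$, $W_1(m_h,m_{h'})\le|h-h'|/N$. Consequently $c_{ij}\le|J(i-j)|/N$. If $\gamma<N$, Dobrushin's condition holds and the infinite-volume Gibbs measure is unique.*

PROOF. Fix $\eta>0$ and $h=\eta e_1$. Let $\kappa_N$ be the supremum of $|\operatorname{Cov}_{m_h}(u,x\cdot e)|$ over unit vectors $e$ and smooth $1$-Lipschitz functions $u$ on $\mathbb R^N$. By Kantorovich duality and differentiation along the segment joining the two fields, it suffices to show $\kappa_N\le1/N$. We compare the dimensions $N$ and $N+2$.

Let $t_N=m_h(x_1)\in(0,1)$. Let $\mathbb E_B$ be the expectation for the probability measure proportional to $e^{\eta x_1}dx$ on the unit ball of $\mathbb R^N$. By Archimedes' theorem, this measure is the projection of $m_h$ in dimension $N+2$. So $\mathbb E_Bx_1=t_{N+2}$. Conditioning on $|x|$, and using that $t_N$ increases with $\eta$, we get $t_{N+2}\le t_N$.

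Put $c=e\cdot e_1$, and let $\beta$ be the ratio of the integrals of $e^{\eta x_1}$ over the ball and over the sphere. The divergence theorem gives

$$m_h(u\,x\cdot e)=\beta\,\mathbb E_B[e\cdot\nabla u+\eta cu],\qquad m_h(u)=\beta\,\mathbb E_B[x\cdot\nabla u+(N+\eta x_1)u].\tag{5.1}$$

Taking $u=1$, we find $t_N=\beta\eta$ and $1=\beta(N+\eta t_{N+2})$. Thus $Nt_N=\eta/(1+\eta t_{N+2}/N)$, which increases when $N$ is replaced by $N+2$. Therefore

$$t_{N+2}\ge\frac N{N+2}\,t_N\ge\frac{t_N}2,\qquad\beta=\frac{1-t_Nt_{N+2}}N\le\frac1N-\frac{t_N^2}{N+2}.\tag{5.2}$$

Since $m_h(x\cdot e)=ct_N$, the identities (5.1) combine into

$$\operatorname{Cov}_{m_h}(u,x\cdot e)=\beta\,\mathbb E_B\big[(e-ct_Nx)\cdot\nabla u\big]-ct_N^2\operatorname{Cov}_B(u,x_1).$$

By (5.2),

$$\mathbb E_B|e-ct_Nx|^2\le1-2c^2t_Nt_{N+2}+c^2t_N^2\le1 .$$

Also $|\operatorname{Cov}_B(u,x_1)|\le\kappa_{N+2}$. Hence $\kappa_N\le\beta+t_N^2\kappa_{N+2}$, and (5.2) gives

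$$\kappa_N-\frac1N\le t_N^2\Big(\kappa_{N+2}-\frac1{N+2}\Big).$$

We have $\kappa_{N+2k}\le1$ and $t_{N+2k}\le t_N<1$. Iteration gives $\kappa_N-1/N\le t_N^{2k}$ for every $k$, which proves the claim. □

We do not know whether also $r_{ij}\le|J(i-j)|/N$. The log-Sobolev inequality nevertheless holds in the whole range $\gamma<N$, by the martingale method of [18, 16].

PROPOSITION 5.5. *For the $N$-vector model with $\gamma<N$, put $c_0=e^{2\gamma}/(N-1)$. Then*

$$\operatorname{Ent}(g^2)\le2c_0\Big(1+\frac{c_0\gamma}{1-\gamma/N}\Big)^2\sum_i\mu(|\nabla_ig|^2).$$

PROOF. Every one-site marginal of every $\mu_S(\cdot|x)$ has log-Sobolev constant at most $c_0$, and satisfies $W_1^2\le2c_0h$ ([26], proof of Lemma 5.4). Let $\nu=f\mu$ be a probability measure with $f$ smooth and positive, and put $b_j^2=\nu(|\nabla_j\log f|^2)$. The two one-site inequalities give

$$\|W_1(\nu_j,\mu_j)\|_{L^2(\nu)}\le c_0b_j .$$

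Order the sites. Let $\mu^k,\nu^k$ be the conditional laws given the first $k$ spins, and put $f_k=\mu^k(f)$. With $U$ the energy,

$$\nabla_k\log f_k=\nu^k(\nabla_k\log f)-(\nu^k-\mu^k)(\nabla_kU).$$

Let $A=(|J(i-j)|)_{i,j\in T}$. For $j\ne k$, the function $\nabla_kU$ is $A_{kj}$-Lipschitz in $x_j$. By Theorem 5.4 and Dobrushin's comparison theorem ([26], Lemma 4.1),

$$|(\nu^k-\mu^k)(\nabla_kU)|\le\sum_{j>k}\big(A(I-A/N)^{-1}\big)_{kj}\,\nu^k\big(W_1(\nu_j,\mu_j)\big).$$

Since $\|A\|\le\gamma$, Minkowski's inequality yields

$$\sum_k\nu(|\nabla_k\log f_k|^2)\le\Big(1+\frac{c_0\gamma}{1-\gamma/N}\Big)^2|b|^2 .$$

By the chain rule and the inequality for the marginals, $\operatorname{Ent}(f)$ is at most $c_0/2$ times the left-hand side. Taking $f=g^2$ and approximating completes the proof. □
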